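# Adaptively Robust Spectral Sparsification in Dynamic Graph Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spectral sparsification of an $n$-vertex graph that is given as a stream of edge insertions and deletions. Near-linear space is known to suffice when the stream is fixed in advance. The known sketches fail when updates may depend on earlier outputs, and generic robustification costs a factor polynomial in the stream length $T$.

We give an adaptively robust algorithm that outputs a $(1\pm\varepsilon)$ spectral sparsifier after every update and uses $n\cdot\mathrm{poly}(\varepsilon^{-1},\log(nT))$ bits. We build on an idea of Cohen, Gribelyuk, Nelson and Stemmer: a hidden sample stays representative under continual observation if each sampling bit has bounded total influence. In a graph sketch this influence is unbounded. We restore the bound by decomposing the graph along a binary tree over time, so that each vertex pair changes only logarithmically often in each term. The result concerns space only. The algorithm takes exponential time, and it reads either a random oracle or a fixed public table.

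## 1 Introduction

Many large graphs change continually and have too many edges to store. In the *dynamic graph stream* model [AGM12], a simple graph on a fixed set $V$ of $n$ vertices starts empty and evolves under two operations:

- $\mathsf{Insert}(e)$ adds an absent edge $e$.
- $\mathsf{Delete}(e)$ removes a present edge $e$.

The algorithm makes one pass and aims for memory near-linear in $n$.

**Spectral sparsifiers.** Let $L_t$ be the Laplacian at time $t$. A sparse graph $H$ with nonnegative weights is a *spectral sparsifier* [ST11] if
$$(1-\varepsilon)L_t\preceq L_H\preceq(1+\varepsilon)L_t. \tag{1}$$
Such a graph approximates all effective resistances, Laplacian eigenvalues, solutions of Laplacian systems, and cuts. We do not require $H$ to be a subgraph, because that requirement forces quadratic space under adaptive updates (Section 2.2).

### 1.1 The Adaptive Streaming Model

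In the adaptive model [BJWY22], a computationally unbounded adversary chooses each update after seeing all earlier outputs. An algorithm is *adaptively robust* if, against every such adversary, all of its outputs are correct with probability at least $1-\delta$.

Gribelyuk et al. [GLW+25] list graph sparsification among the problems that have robust algorithms for insertion-only streams, but no known sublinear-space robust algorithm once deletions are allowed. We consider the spectral form of this problem.

> **Question 1.** Can a spectral sparsifier be maintained under $T$ adaptive insertions and deletions using $n\cdot\mathrm{poly}(\varepsilon^{-1},\log(nT/\delta))$ bits?

### 1.2 Main Contribution

The answer is yes.

**Theorem 1 (Robust spectral sparsification; informal).** *There is an adaptively robust algorithm for dynamic graph streams that uses $n\cdot\mathrm{poly}(\varepsilon^{-1},\log(nT/\delta))$ bits and outputs a graph satisfying (1) at every step.*

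The output determines the connected components, so $\Omega(n)$ bits are needed even without adaptivity. We know of no earlier $o(n^2)$ bound for robust spectral sparsification on dynamic streams of arbitrary polynomial length. Theorem 3 gives the formal statement, including the treatment of randomness.

### 1.3 Review of Prior Work

For non-adaptive streams, Ahn, Guha and McGregor [AGM12] obtained cut sparsifiers, and Kapralov et al. [KLM+14] obtained spectral sparsifiers, in $\tilde O(n/\varepsilon^2)$ space. Robust sparsification is well studied for insertion-only streams [BHM+21, KS25, CWXZ25, GKP+26]. Adaptive $(1\pm\varepsilon)$ spectral sparsifiers with fast updates were obtained recently [ASR26], in a model that permits storing the whole graph.

Generic wrappers [BJWY22, HKM+20] pay polynomially in the number of significant changes of the output. With deletions this number can be $\Theta(T)$.

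The estimator–corrector–learner framework [GLW+26a, GLW+26b, GLL+26] avoids this cost for $F_p$ with $p\le2$ and for related statistics. We borrow its use of fresh sketches and learners at the nodes of a time tree. That framework bounds the total number of corrections that a sketch takes part in. Our sketches take part in about $n$ corrections, and we cannot afford any polynomial dependence on this number.

Cohen, Gribelyuk, Nelson and Stemmer [CGNS26] account for each random bit separately. They treat the sampling bits of a resettable sketch as private data and observe that each has bounded total effect on the binary tree mechanism [DNPR10, CSS11]. Accuracy then follows from the generalization property of differential privacy [DFH+15, BNS+16]. This is our starting point. Their sketches store the sample explicitly and resample at every insertion, and their error is relative to the largest past value. We need error relative to the current graph.

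### 1.4 Overview and Road Map

A graph sketch samples by hashing, so the same random bit governs a pair however often the pair is toggled. We therefore give each node of a time tree an *anchor graph*, which records a past value of every pair and is refreshed only $O(\log(nT/\varepsilon\delta))$ times per pair. The current graph is a telescoping sum of differences of anchor graphs. Each difference is sampled with its own hidden bits, and these bits have bounded influence.

Three difficulties remain.

1. **Stale anchors add noise to the sketch.** A linear sketch cannot forget a set of pairs after the fact. We split the vertices into overlapping clusters with Lipschitz cutoffs. The residue left by a split is then controlled by the *energy* of the splitting vector.
2. **The noise must be measured robustly.** We measure it with a Gaussian sketch. A bound on the bias of individual entries would not suffice, since small biases could add up coherently. We prove that bounded influence keeps the posterior symmetric and strongly log-concave.
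3. **The sample cannot be published.** We publish a learned graph instead. The clusters allow us to store its $\binom n2$ weights in near-linear space.

We use several known tools. The learner is a form of private multiplicative weights [HR10] with a Winnow-type analysis [Lit88]; see also [GGK+25] for relative error. Charging a unit only for positive answers that involve it comes from [KMS21, CL23], and the posterior view of generalization from [JLN+20]. The clusters are in the spirit of sparse covers [AP90], and the chaining argument follows the approach of [BLM89].

Section 2 reviews the standard sketch and states the theorem. Section 3 describes the algorithm. Appendices A–D contain the proofs.

## 2 Robust Spectral Sparsification

Let $E$ be the set of all vertex pairs, each with a fixed orientation. Let $x_t\in\{0,1\}^E$ be the graph at time $t\in\{0,\dots,T-1\}$, with $x_0=0$. For $e=(u,v)$ write $b_e=\mathbf 1_u-\mathbf 1_v$ and $\nabla_e\phi=\phi_u-\phi_v$. For $y\in\mathbb R^E$ let $L(y)=\sum_e y(e)b_eb_e^\top$, and write $y(F)=\sum_{e\in F}y(e)$. Let $I_\perp$ be the projection orthogonal to the constant vectors.

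For the Laplacian $K$ of a connected graph, write $\|\phi\|_K^2=\phi^\top K\phi$ and $R_e=b_e^\top K^+b_e$. Recall that $|\nabla_e\phi|\le\sqrt{R_e}\,\|\phi\|_K$.

### 2.1 Standard Sketch

The sketch of [KLM+14] samples pairs at geometrically decreasing rates. For each rate and vertex it stores a CountSketch [CCF02] of the sampled incidence vector. By linearity, it can form a CountSketch of the sampled entries of $(x_t(e)\nabla_e\phi)_e$ for any $\phi$.

If $\phi$ is the electrical potential of $e$ and the rate is about $R_e$, then $e$ is a heavy coordinate whenever it is present and sampled. The potentials come from a chain of successively better approximations $K$ [LMP13].

### 2.2 Vulnerability to Adaptive Attacks

The standard sketch publishes edges of the graph. The argument of [CGS22] for spanning forests shows that this is fatal.

**Claim 2.** *A robust algorithm whose sparsifiers are reweighted subgraphs needs $\Omega(n^2)$ bits when $T\ge n^2$ and $\delta\le1/3$.*

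*Proof.* Insert an arbitrary graph. Starting from the memory state, repeatedly delete all edges of the output until the output is empty. This recovers the graph with probability at least $2/3$. ∎

### 2.3 Robustification

**Theorem 3 (Robust Spectral Sparsification).** *For $\varepsilon,\delta\in(0,1)$ there is a one-pass algorithm with $n\cdot\mathrm{poly}(\varepsilon^{-1},\log(nT/\delta))$ bits of memory that has the following guarantee. Against any adaptive adversary, with probability at least $1-\delta$, it outputs at every time $t<T$ a graph with $O(n/\varepsilon^2)$ edges that satisfies (1). It needs read-only access to either one of the following:*

- *a random string hidden from the adversary;*
- *a fixed table, depending only on $n,T,\varepsilon,\delta$, which the adversary may know.*

*In the second case, all random bits that the algorithm retains count toward its memory.*

The theorem extends to polynomially bounded integer weights when each update inserts or deletes an edge with its full weight. Run one copy for each binary digit and add the outputs.

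**Parameters.** Assume that $n\ge2$, that $T$ is a power of two, and that $1/\varepsilon$ is an integer. Let $\ell=\lceil C\log_2(nT/\varepsilon\delta)\rceil$ for a large constant $C$.

A quantity is *polynomial* if it is bounded by a fixed polynomial in $n,T,\ell,1/\varepsilon$ that does not depend on $C$. It is *negligible*, written $\mathrm{negl}$, if it is at most a polynomial times $2^{-\ell}$. We choose $C$ last, so that each negligible quantity below is smaller than $\delta$ and than each inverse polynomial that we use. We write $A\lesssim A'$ for $A\le\ell^{O(1)}A'$, with an absolute exponent.

Choose powers of two
$$s\ll M\ll U\ll B\ll N\ll 1/\kappa\ll\Lambda\ll W$$
in this order. Each is within a factor two of a fixed power of $\ell/\varepsilon$, whose exponent is sufficiently large in terms of the earlier exponents. Put
$$\gamma=U^{-2},\qquad \eta=\frac{\gamma}{2M},\qquad q=5\ell^2,\qquad \lambda=\frac{\varepsilon}{8n^4}.$$

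The main subroutine receives a public sparse Laplacian $K$ with
$$L_t\preceq K,\qquad \lambda I_\perp\preceq K\preceq 2n^2I_\perp. \tag{2}$$
In particular, $n^{-2}\le R_e\le2/\lambda$.

## 3 Robust Sketch Design

### 3.1 Time Tree and Anchors

Consider the binary tree of dyadic time intervals. A node is created just after the update at its first time, and it is discarded after its last time. The active nodes form a root-to-leaf path.

Each node $\nu$ has $\ell$ *covers*, numbered $0,\dots,\ell-1$. A cover initially holds every pair, and over time it may *drop* pairs permanently. The *level* $\mathrm{lev}_\nu(e)$ is $0$ if no cover has dropped $e$. Otherwise it is one more than the largest index of a cover that has. Thus levels only increase, and a pair of level $i$ is held by cover $i$.

The *anchor* $Z_\nu(e)$ is the value that $x(e)$ had when $\mathrm{lev}_\nu(e)$ last changed, or at the creation of $\nu$ if it never changed. Let $Y_\nu=x_t-Z_\nu$.

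For each ordered pair $(\nu,\nu')$ of adjacent active nodes and each level $i$, define a *target*
$$X=\{e:\ \mathrm{lev}_\nu(e)=i,\ Z_\nu(e)=1,\ Z_{\nu'}(e)=0\}.$$
This target belongs to cover $i$ of $\nu$. A cover has at most three targets during its life. The last two conditions in the definition are equivalent to $Y_{\nu'}(e)-Y_\nu(e)=1$.

The leaf has $Z=x_t$, and we will show that the root has $Z=0$. Telescoping gives
$$x_t=\sum_X\pm\mathbf 1_X, \tag{3}$$
where the sign is positive when $\nu$ is the child. There are at most $2\ell^2$ terms.

### 3.2 Covers

A cover is a collection of *clusters*. A cluster is a nonempty set $P\subseteq V$ together with a function $\chi_P:V\to[0,1]$ whose support is $P$. An incidence $(v,P)$ is a *copy* of $v$. Each pair held by the cover is *owned* by exactly one cluster.

Initially there is a single cluster $V$, with $\chi=1$, which owns all pairs. The cover also keeps vertex weights $w(v)$, initially $2^{-\ell}$.

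A *grid vector* has entries in $2^{-\ell}\mathbb Z$, and a *width* $\omega$ is a power of two. Let $m_P(\phi)$ be the median of $\phi$ on $P$, taking the midpoint when $|P|$ is even. Define
$$D^+(\phi,\omega)=\{v:\ \phi_v-m_P(\phi)\ge\omega\text{ for some }P\ni v\},$$
$$D(\phi,\omega)=D^+(\phi,\omega)\cup D^+(-\phi,\omega),\qquad \mathrm{cost}(\phi,\omega)=(3q\|\phi\|_K/\omega)^2.$$

**Split$(\phi,\omega)$.** Do nothing if $D^+(\phi,\omega)=\emptyset$. Otherwise, independently for each cluster $P$:

1. Draw $j\in\{0,\dots,q\}$ with $\Pr[j\le j']=(1+\frac1{4\ell})^{j'-q}$. Abort if $j=0$.
2. For $v\in P$ let $y_v=3q(\phi_v-m_P(\phi))/\omega-3(j-1)$. Let the cutoffs $c_v^-$ and $c_v^+$ be $3-y_v$ and $y_v$, respectively, clamped to $[0,1]$.
3. Replace $P$ by a *lower* cluster with function $\chi_Pc^-$ and an *upper* cluster with function $\chi_Pc^+$. Discard an empty cluster.
4. A pair owned by $P$ passes to the lower cluster if both endpoints have $y\le2$. Otherwise it passes to the upper cluster if both have $y\ge1$. Otherwise it is dropped.

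A copy *stays* if $y_v\le0$, is *duplicated* if $0<y_v<3$, and *moves* if $y_v\ge3$. Three facts follow directly.

- The upper cluster has at most $|P|/2$ vertices, and every vertex of $D^+(\phi,\omega)$ has a copy that moves.
- A dropped pair has $|\nabla_e\phi|>\omega/3q$. By (2), at most $\mathrm{cost}(\phi,\omega)$ current edges are dropped.
- An executed split has cost at least $\lambda$, since some pair has $|\nabla_e\phi|\ge\omega$.

Ownership can be stored compactly. A cluster has at most $\log_2n$ upper steps in its ancestry, and each copy stores the bit $[y_v>2]$ for each of them. Then $P$ owns $(u,v)$ exactly when $\chi_P(u)=\chi_P(v)=1$ and, at every upper step, at least one of the two bits is set.

**Probe$(\phi,\omega)$.** If $w(D^+(\phi',\omega))>s\cdot\mathrm{cost}(\phi,\omega)$ for some $\phi'\in\{\phi,-\phi\}$, call Split$(\phi',\omega)$ for one such $\phi'$. If Probe does not split, then
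$$w(D(\phi,\omega))\le2s\cdot\mathrm{cost}(\phi,\omega). \tag{4}$$

### 3.3 Linear Sketches

A cluster $P$ in cover $i$ of $\nu$ has an implicit matrix $A_P\in\mathbb R^{E\times P}$, initially zero. It changes in two ways.

- An update $\pm1$ to a pair $e=(u,v)$ with $\mathrm{lev}_\nu(e)\ge i$ adds $\pm\chi_P(u)\chi_P(v)b_e^\top$ to row $e$.
- At a split, each new cluster inherits $A_P$, with column $v$ multiplied by the square of its cutoff at $v$.

Along the chain of owners of a pair, both cutoffs always equal one. Therefore
$$\text{if }\mathrm{lev}_\nu(e)=i\text{ and }P\text{ owns }e,\text{ then row }e\text{ of }A_P\text{ is }Y_\nu(e)b_e^\top. \tag{5}$$

At its creation, each node draws independent *hidden objects*:

- a standard Gaussian matrix $\Gamma\in\mathbb R^{\Lambda\times E}$, discretized as described after Lemma 7;
- for each *scale* $k$, a mask $\xi\in\{0,1\}^E$ with independent entries of mean $p=\min(1,\Lambda/k)$.

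The scales are the at most $\ell$ powers of two that arise in Section 3.5.

For each column of each $A_P$ we store its image under $\Gamma$. For each mask of $\nu$ or of its parent, we also store a CountSketch of the masked column. All CountSketches use the same hash functions, with $O(\ell)$ rows of $W$ buckets. A target is always sampled with the masks of the parent among its two nodes.

### 3.4 Private Tests

The hidden objects influence the output only through randomized tests. Let $\sigma(z)=1/(1+e^{-z})$.

A *noise test* on $g\in\mathbb R^E$ fires with probability $\sigma(\kappa(\|\Gamma g\|^2-\Lambda))$. It *errs* if it fires while $\|g\|^2\le1/16$, or is silent while $\|g\|^2\ge16$.

A *count test* $(F,\tau,\varsigma,r)$ at scale $k$ has a set $F\subseteq E$, a threshold $\tau$, a sign $\varsigma$, and an integer *size* $r\ge1$.

- If $k>\Lambda$, it fires with probability $\sigma(\kappa\varsigma(\xi(F)-p\tau))$.
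- If $k\le\Lambda$, then $\xi\equiv1$, and it fires exactly when $\varsigma(|F|-\tau)\ge0$.

It *errs* if it fires while $\varsigma(|F|-\tau)\le-\gamma rk$, or is silent while $\varsigma(|F|-\tau)\ge\gamma rk$.

### 3.5 Queries and Hypotheses

Let $r^*$ be the least power of two that is at least $n$.

**Lemma 4 (Nets).** *For $r=1,2,4,\dots,r^*$ there is a set $\mathcal N_r$ of at most $2^{2\ell r}$ grid vectors of $K$-norm at most $3$, with the following property. Every $\phi$ with $\|\phi\|_K\le1$ has approximants $\phi^r\in\mathcal N_r$ such that $\phi^1=0$ and, for all $e$,*
$$|\nabla_e(\phi-\phi^r)|\le2\sqrt{R_e/r},\qquad |\nabla_e(\phi-\phi^{r^*})|\le\mathrm{negl}.$$

*Proof.* For $r<r^*$, start at $\phi'=0$. While some $e$ has $|\nabla_e(\phi-\phi')|>\sqrt{R_e/r}$, add $\pm K^+b_e/\sqrt{rR_e}$ to $\phi'$, with the sign of the discrepancy. Each step decreases $\|\phi-\phi'\|_K^2$ by more than $1/r$. So there are fewer than $r$ steps, and at the end $\|\phi'\|_K\le2$.

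Let $\mathcal N_r$ consist of the grid roundings of all such sums of norm at most $2$. There are at most $(n^2+1)^r$ of them, and rounding has negligible effect. For $r^*$, take all grid vectors of norm at most $3$ whose first coordinate is zero. ∎

A *link* of size $r<r^*$ is a pair $(\alpha,\beta)=(\phi''-\phi',\phi''+\phi')$, with $\phi'\in\mathcal N_r$ and $\phi''\in\mathcal N_{2r}$, such that $|\nabla_e\alpha|\le4\sqrt{R_e/r}$ for all $e$. Both vectors have $K$-norm at most $6$, so $|\nabla_e\alpha|,|\nabla_e\beta|\le9/\sqrt\lambda$.

An *amplitude* $a$ is a power of two between $a_0$ and $18/\sqrt\lambda$. Here $a_0$ is the largest power of two that is at most $\sqrt\lambda/(9Un^2)$. A link and an amplitude determine the scale $k=256/(ra^2)$.

Fix a cover. The *label* of a copy $(v,P)$ for a vector $\phi$ and width $\omega$ is $\phi_v-m_P(\phi)$, rounded toward zero to a multiple of $\omega$. The vertices with a nonzero label are exactly those in $D(\phi,\omega)$. For a held pair $e$, let $\nabla^\omega_e\phi$ be the difference of the two labels in its owner. Then $|\nabla_e^\omega\phi-\nabla_e\phi|<2\omega$.

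Let $\mathrm{clip}_a$ clamp to $[-a,a]$, and put $\mathrm{band}_a=\mathrm{clip}_{2a}-\mathrm{clip}_a$. On held pairs define
$$J_0=\{e:|\nabla_e^{a/16}\alpha|>3a/8\},\qquad f(e)=\mathrm{band}_a(\nabla_e^{\gamma a}\alpha)\cdot\mathrm{clip}_{Ua}(\nabla_e^{\gamma a}\beta).$$
The *queries* of $(\alpha,\beta,a)$ are the nonempty sets $\{f>\theta\}$ and $\{f<-\theta\}$, for $\theta\in\{0\}\cup\{|f(e)|\}_e$. Among held pairs, every query $J$ satisfies
$$J\subseteq\{|\nabla_e\alpha|>a/2\}\subseteq J_0\subseteq\{|\nabla_e\alpha|>a/4\}\subseteq\{R_e\ge1/k\}. \tag{6}$$

Each target has a *hypothesis* $h$, which assigns a weight in $[h_0,1]$ to each held pair and zero to each dropped pair. Here $h_0=(1+\eta)^{-\ell/\eta}\in[e^{-\ell},2^{-\ell}]$, and the weights start at $h_0$. A *correction* $(J,\varsigma)$ multiplies $h$ on $J$ by $(1+\eta)^\varsigma$ and clamps the result to $[h_0,1]$.

A correction is recorded only at the copies that have a nonzero label for $\alpha$ or $\beta$. We say that it *marks* those vertices. A record holds the two labels of the copy, a serial number, the name of the target, and the scalar parameters. Copies inherit their records at splits. To evaluate $h(e)$, replay the records of the two endpoints in the owner of $e$, reading a missing label as zero.

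### 3.6 The Algorithm

**Algorithm 1: Fit$(K)$.** Repeat the following pass until one runs to completion. A split or a fired test ends the current pass, once the stated reaction has been carried out.

1. *Noise.* For each active node $\nu$ and each pair $e=(u,v)$, work in cover $\mathrm{lev}_\nu(e)$, and let $P$ be the owner of $e$.
   - Let $\phi$ minimize $\|\phi\|_K$ over grid vectors in $[0,1]^V$ with $\phi_u=1$ and $\phi_v=0$. Call Probe$(\phi,1/4)$.
   - On $P$, let $\psi=\phi-m_P(\phi)-\mathrm{clip}_{1/4}(\phi-m_P(\phi))$.
   - Run the noise test on $A_P\psi/\sqrt{64s\cdot\mathrm{cost}(\phi,1/4)}$. If it fires, double $w$ on $D(\phi,1/4)$.
2. *Overflow.* For each target $X$, link $(\alpha,\beta)$ and amplitude $a$:
   - Call Probe$(\alpha,a/16)$.
   - Run the count test $(X\cap J_0,\,Mrk/2,\,+,\,r)$. If it fires, double $w$ on $D(\alpha,a/16)$.
3. *Learning.* For each target $X$, link, amplitude, query $J$ and sign $\varsigma$:
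   - Run the count test $(X\cap J,\ h(J)+2\varsigma\gamma rk,\ \varsigma,\ r)$.
   - If it fires, apply the correction $(J,\varsigma)$. Then, with probability $1/B$, call Split$(\phi,\gamma a)$ for a uniformly chosen $\phi$ among $\pm\alpha,\pm\beta$.

Return $\hat L=\sum_X\pm L(h_X)$, with the signs of (3).

Within a step of a pass, we skip a count test whose target, labels and scalar parameters repeat those of an earlier one. The algorithm aborts if cover $\ell-1$ is split. It also aborts if, in some cover, a vertex has more than $2\ell^2$ copies or more than $64B\ell^3$ marks.

**Evaluating count tests.** In Step 1 we have $\|\phi\|_K^2\le2/R_e$, $\|\psi\|_\infty\le1$ and $\nabla_e\psi\ge1/2$. By (5), coordinate $e$ of the masked vector $A_P\psi$ equals $\xi_eY_\nu(e)\nabla_e\psi$. We estimate it by CountSketch and round to the nearest of its three possible values. Doing so at both nodes of a target determines $\xi_e\mathbf 1_X(e)$.

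**Algorithm 2: Output.** Let $\varepsilon'=\varepsilon/100$. At each time, start with $K$ equal to the Laplacian of a star with edge weights $n$. Repeat $\ell$ times: compute $\hat L=\mathrm{Fit}(K)$, and replace $K$ by the first Laplacian $K'$ with $O(n/\varepsilon^2)$ edges and $O(\ell)$-bit weights such that
$$\hat L+\varepsilon'K+\lambda I_\perp\preceq K'\preceq(1+\varepsilon')(\hat L+3\varepsilon'K+\lambda I_\perp). \tag{7}$$
Output the final graph after deleting its edges of weight at most $\lambda n$.

## 4 Conclusion

Adaptivity costs at most a $\mathrm{poly}(\varepsilon^{-1},\log(nT/\delta))$ factor in space for spectral sparsification in dynamic streams, provided the output need not be a subgraph.

Three questions remain open. The first is whether polynomial time is possible, since our search for a violated query is exhaustive. The second is whether the table can be replaced by an explicit generator. The third is whether the dependence on $\varepsilon$, which we did not optimize, can be reduced to $\varepsilon^{-2}$.

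## A Privacy Layer

An *analyst* is a deterministic strategy that poses boundedly many tests on one hidden object. It chooses each test from the earlier answers and stops at the first error. A test *involves* $e$ if $e\in F$ or $g_e\ne0$. The analyst is *$N$-bounded* if, on every sequence of answers, each pair is involved in at most $N$ fired tests.

Let $\sigma_j$ be the firing probability of test $j$. Let $I_e$ be the sum of $\sigma_j$ over the tests that involve $e$.

**Lemma 5 (Bounded influence).** *For an $N$-bounded analyst, $\mathbb E\,e^{I_e/2}\le2^N$.*

*Proof.* Condition on the hidden object and the past. Then $\mathbb E\,2^{-\mathbf 1[j\text{ fires}]}=1-\sigma_j/2\le e^{-\sigma_j/2}$. So the product of $e^{\sigma_j/2}2^{-\mathbf 1[j\text{ fires}]}$ over the tests involving $e$ is a supermartingale. ∎

### A.1 Robust Sampling

**Lemma 6.** *Let $k\ge2\Lambda$. Suppose an $N$-bounded analyst poses at most $2^{7\ell r}$ count tests of each size $r$, all with $|F|\le Mrk$. Then the probability of an error is negligible.*

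*Proof.* Let $\rho=\gamma/(16M)$. By the choice of $\kappa$ we have $9\kappa N\le\rho$.

**Privacy.** Let $\pi$ be the complete sequence of answers. Call $(\xi,\pi)$ *good* if $I_e\le4N$ for all $e$. By Lemma 5, this fails with probability at most $n^2e^{-N}$.

Flip one bit of $\xi$ in a good pair. The log-likelihood of a fired test involving that bit changes by at most $\kappa$. That of a silent test changes by at most $2\kappa\sigma_j$, because $|(\ln(1-\sigma))'|=\sigma$ and $\sigma(z+\kappa)\le e^\kappa\sigma(z)$. Hence $\Pr[\pi\mid\xi]$ changes by a factor of at most $e^{9\kappa N}\le e^\rho$.

**Generalization.** Fix $\pi$, and let $F$ and $r$ belong to its last test. Put $\bar m=p|F|$ and $d=\gamma r\Lambda/2$, so that $d/2\ge\max(1,4\rho\bar m)$. Define
$$a_m=\Pr[\pi,\ \xi(F)=m],\qquad a'_m=\Pr[\pi,\ \xi(F)=m,\ \text{not good}].$$
Double counting the flips of a one in $F$, and then of a zero in $F$, gives
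$$m(a_m-a'_m)\le e^\rho\tfrac p{1-p}(|F|-m+1)\,a_{m-1},$$
$$(|F|-m)(a_m-a'_m)\le e^\rho\tfrac{1-p}p(m+1)\,a_{m+1}.$$

For $m\ge\bar m+d/2$, the first inequality gives
$$a_m-a_m'\le e^\rho(\bar m/m)\,a_{m-1}\le e^{-\rho}a_{m-1}.$$
For $m+1\le\bar m-d/2$, the second gives
$$a_m-a'_m\le e^\rho((m+1)/\bar m)\,a_{m+1}\le e^{-\rho}a_{m+1}.$$

Sum each inequality over a tail and iterate $\lfloor d/2\rfloor$ times. This yields
$$\Pr[\pi,\ |\xi(F)-\bar m|\ge d]\le2e^{-\rho\lfloor d/2\rfloor}\Pr[\pi]+\tfrac4\rho\Pr[\pi,\ \text{not good}].$$
The sum of the right side over $\pi$ is negligible.

**Mechanism noise.** An erring test is always the last one. So it remains to consider errors by tests with $|\xi(F)-p|F||<\gamma r\Lambda/2$. Such a test errs with conditional probability at most $e^{-\kappa\gamma r\Lambda/2}$. The sum $\sum_r2^{7\ell r}e^{-\kappa\gamma r\Lambda/2}$ is negligible. ∎

### A.2 Robust Norm Estimation

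We use the following consequence of the Bakry–Émery criterion [BGL14]. Under a probability density proportional to $e^{-Q}$ with $\mathrm{Hess}\,Q\succeq I/2$, every $1$-Lipschitz function has variance at most $2$. It also deviates from its mean by $d$ or more with probability at most $2e^{-d^2/4}$.

**Lemma 7.** *Suppose an $N$-bounded analyst poses polynomially many noise tests, all with $\|g\|^2\le16$. Then the probability of an error is negligible.*

*Proof.* Condition on the answers $\pi$ that precede a given test. Let $g_j$ be the earlier vectors and let $z_j=\kappa(\|\Gamma g_j\|^2-\Lambda)$. The posterior density of $\Gamma$ is proportional to $e^{-Q}$, where
$$Q=\tfrac12\|\Gamma\|_F^2-\sum_{\text{fired}}\ln\sigma(z_j)-\sum_{\text{silent}}\ln(1-\sigma(z_j)).$$
Its Hessian is
$$I-\sum_{\text{fired}}(1-\sigma_j)\,\mathrm{Hess}\,z_j+\sum_{\text{silent}}\sigma_j\,\mathrm{Hess}\,z_j+\sum_j\sigma_j(1-\sigma_j)(\mathrm{grad}\,z_j)(\mathrm{grad}\,z_j)^\top.$$
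Here $\mathrm{Hess}\,z_j$ acts as $2\kappa g_jg_j^\top$ on each row of $\Gamma$. For any vector $y$, Cauchy–Schwarz gives
$$\langle g_j,y\rangle^2\le16\sum_{e\in\mathrm{supp}\,g_j}y_e^2. \tag{8}$$

**Upper bound.** By (8), $\mathrm{Hess}\,Q\succeq(1-32\kappa N)I\succeq I/2$. Since $Q$ is even, the posterior has mean zero. Hence $\mathbb E[\|\Gamma y\|^2\mid\pi]\le2\Lambda$ for every unit vector $y$.

**Lower bound.** Apply Lemma 5 together with the inequalities of Jensen and Markov. Except for a negligible set of $\pi$, we have $\mathbb E[I_e\mid\pi]\le4N$ for all $e$.

Let $\partial_i$ denote differentiation of row $i$ in the direction $y$. We have $(1-\sigma_j)\kappa\|\Gamma g_j\|^2=(1-\sigma_j)(z_j+\kappa\Lambda)\le1+\kappa\Lambda$. With (8), this gives
$$\sum_i\partial_i^2Q\le\Lambda+\sum_j\sigma_j\langle g_j,y\rangle^2\big(2\kappa\Lambda+4\kappa(1+\kappa\Lambda)\big)\le\Lambda\Big(1+160\kappa\sum_ey_e^2I_e\Big).$$
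The posterior mean of the right side is at most $2\Lambda$.

Integration by parts under the posterior gives $\mathbb E[\langle\Gamma_i,y\rangle\,\partial_iQ]=1$ and $\mathbb E(\partial_iQ)^2=\mathbb E\,\partial_i^2Q$. By Cauchy–Schwarz, $\mathbb E\langle\Gamma_i,y\rangle^2\ge1/\mathbb E\,\partial_i^2Q$. Summing over $i$ and using convexity gives $\mathbb E[\|\Gamma y\|^2\mid\pi]\ge\Lambda/2$.

**Concentration.** The function $\|\Gamma y\|$ is $1$-Lipschitz, so its posterior mean lies in $[\sqrt{\Lambda/2-2},\sqrt{2\Lambda}]$. Thus $\|\Gamma y\|^2\in[\Lambda/4,4\Lambda]$, except with probability $e^{-\Omega(\Lambda)}$.

Take $y$ to be the direction of the given test; a zero vector needs no estimate. On the event above, the test errs with probability at most $e^{-3\kappa\Lambda/4}$. A union bound over the tests finishes the proof. ∎

The algorithm clamps the entries of $\Gamma$ to $[-\ell,\ell]$ and rounds them to the grid. Clamping is needed with negligible probability, and rounding changes each firing probability negligibly. So Lemma 7 also holds for the discretized matrix.

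## B Analysis of the Covers

We analyze an *ideal run*, in which tests are evaluated directly from the true vectors and sets. It differs from the algorithm in three further ways.

- **Truncation.** A noise vector with $\|g\|>4$ is rescaled to norm $4$. At scales $k>\Lambda$, an overflow set with more than $Mrk$ pairs is cut down to its first $Mrk$ pairs.
- **Guards.** After Step 1 completes, consider each of its vectors $A_P\psi$ and each distinct set $G=\{e':(A_P\psi)_{e'}^2>\theta\}$ with $\theta\ge0$. For each mask of scale $k>\Lambda$ belonging to that node or its parent, pose the count test $(G,|G|+rk,+,r)$ with $r=\max(1,\lceil|G|/k\rceil)$. A guard that fires has erred.
- **Stopping.** The run stops at the first abort, or at the first error before reacting to it.

The lemmas in this section assume (2) for all calls to Fit so far. Appendix C verifies this by induction.

### B.1 Copies and Marks

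Because of the abort rule, a vertex never has more than $4\ell^2$ copies in a cover. A move halves the size of the cluster containing the copy. So the copies of a vertex make at most $4\ell^3$ moves in total.

By (4), a weight is at most polynomial whenever it is doubled. So each weight is doubled at most $2\ell$ times.

Every interrupted pass moves a copy, doubles a weight, or marks a vertex. Hence the number of passes is polynomial.

**Lemma 8.** *The probability of an abort caused by $j=0$, by too many copies, or by too many marks is negligible.*

*Proof.* Each draw has $\Pr[j=0]\le e^{-\ell}$.

For a vertex $v$, let $\Psi=\sum_{P\ni v}(1+\log_2|P|)$. This bounds the number of copies of $v$. A duplication increases $\Psi$ by at most $\ell$, a move decreases it by at least one, and staying does not increase it.

A given copy is duplicated for at most one value $j'$ of $j$, and it moves whenever $j<j'$. (Count $j=0$ as a move.) By the choice of distribution, $\Pr[j=j']=\Pr[j<j']/(4\ell)$. The expected factor that this copy contributes to $e^{\Psi/\ell}$ is therefore at most
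$$1+2\Pr[j=j']-\Pr[j<j']/(2\ell)=1.$$
Different clusters use independent draws, so $e^{\Psi/\ell}$ is a supermartingale. It starts at no more than $e$. Hence $\Psi$ ever exceeds $2\ell^2$ with probability at most $e^{-\ell}$.

Finally, a correction that marks $v$ causes a copy of $v$ to move with probability at least $1/(4B)$. As in Lemma 5, the probability of $64B\ell^3$ marks with at most $4\ell^3$ moves is at most $2^{4\ell^3}e^{-8\ell^3}$. ∎

### B.2 Residue and Weights

Fix a node and its cover $i$. Let $x^{\rm in}(e)$ be the value of $x(e)$ when the level of $e$ first becomes at least $i$, and let it be zero if this never happens. For $i=0$ this is the value at the creation of the node. Summing over the splits $(\phi_j,\omega_j)$ of this cover, at times $t_j$, define
$$\mu(e)=x^{\rm in}(e)+\sum_jx_{t_j}(e)\,(3q\nabla_e\phi_j/\omega_j)^2.$$
Every pair that ever lies in a target of this cover has $\mu(e)\ge1$. Let $\mu[D]$ be the total of $\mu$ over the pairs with an endpoint in $D$.

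**Lemma 9 (Residue).** *In Step 1, $\|A_P\psi\|\le\|\phi\|_K+\ell^{O(1)}\sqrt{\mu[D(\phi,1/4)]}$.*

*Proof.* Let $\tilde x(e)=x_t(e)\mathbf 1[\mathrm{lev}(e)\ge i]$. Row $e$ of $A_P$ is supported on the endpoints $u,v$ of $e$. For an endpoint $v\in P$, write
$$A_P(e,v)=b_e(v)\big(\chi_P(u)\chi_P(v)\tilde x(e)+\mathrm{res}(e,v)\big).$$

Stream updates leave $\mathrm{res}$ unchanged. The entry of $e$ into level at least $i$ changes it by at most $x^{\rm in}(e)$. A split with cutoff $c$ replaces it by
$$c_v^2\,\mathrm{res}(e,v)+\chi_P(u)\chi_P(v)\tilde x(e)\,c_v(c_v-c_u).$$

The new term has magnitude at most $x_{t_j}(e)\cdot3q|\nabla_e\phi_j|/\omega_j$. It is nonzero only if a copy of $u$ or $v$ moves or is duplicated, which happens $O(\ell^3)$ times. By Cauchy–Schwarz, $\mathrm{res}(e,v)^2\lesssim\mu(e)$.

Within $P$ we have $|\nabla_e\psi|\le|\nabla_e\phi|$. So by (2), the $\tilde x$ part of $A_P\psi$ has norm at most $\|\phi\|_K$. The bound on the residue part follows because $\|\psi\|_\infty\le1$ and $\mathrm{supp}\,\psi\subseteq D(\phi,1/4)$. ∎

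**Lemma 10 (Weights).** *At all times, $w(V)\lesssim\mu(E)+\mathrm{negl}$.*

*Proof.* We show that whenever $w$ is doubled on a set $D$, we have $w(D)\lesssim\mu[D]$.

Suppose a noise test fires without error, and let $c=\mathrm{cost}(\phi,1/4)\ge\|\phi\|_K^2$. Then $\|A_P\psi\|^2>4sc$. Lemma 9 gives $sc\lesssim\mu[D]$, and (4) gives $w(D)\le2sc$.

Suppose an overflow test fires without error. Every pair of $J_0$ has an endpoint in $D$, so $\mu[D]\ge|X\cap J_0|\ge Mrk/4$. By (4), $w(D)\le648q^2s\,rk\le Mrk/4$.

Each vertex is doubled at most $2\ell$ times, so the quantities $\mu[D]$ sum to at most $4\ell\mu(E)$. ∎

### B.3 Corrections

**Lemma 11.** *The sum of $rk$ over the corrections of one target is $\lesssim M\gamma^{-2}\mu(E)+\mathrm{negl}$.*

*Proof.* Use the potential $\Phi=h(E)+\sum_{e\in X}\ln(1/h(e))\ge0$.

Consider a correction $(J,\varsigma)$, and let $y=|X\cap J|$. Step 2 of this pass was silent and correct, so (6) gives $y\le Mrk$. Hence $\eta y\le\gamma rk/2$. The fired test did not err, so $\varsigma(y-h(J))>\gamma rk$.

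Before clamping, an upward correction changes $\Phi$ by
$$\eta h(J)-y\ln(1+\eta)\le-\eta\,(y-h(J)-\eta y).$$
A downward correction changes it by
$$-\tfrac\eta{1+\eta}h(J)+y\ln(1+\eta)\le-\tfrac\eta{1+\eta}(h(J)-y-\eta y).$$
Both are at most $-\eta\gamma rk/4$. Clamping at $1$ does not increase $\Phi$, and clamping at $h_0$ increases it negligibly. So each correction decreases $\Phi$ by at least $\eta\gamma rk/8$.

The initial value of $h(E)$ is negligible. Otherwise $\Phi$ gains only when a pair starts in $X$ or joins it, and it then gains at most $\ell$. This happens at most $\ell$ times per pair, because the pair has at most $\ell$ successive anchors in the other node. ∎

### B.4 Bounding the Number of Levels

**Lemma 12.** *The probability that some node splits its cover $\ell-1$ is negligible. The root never splits any cover.*

*Proof.* Fix a node. Let $C_i$ be the total cost of the splits of cover $i$, including a final aborting split. Let $S_i=\sum_{j\ge i}C_j$ and $S_{-1}=n^2+S_0$.

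A pair reaches level at least $i\ge1$ only by being dropped from a cover $j\ge i-1$. Hence, for every cover $i$,
$$\mu(E)\le S_{i-1}+C_i\le2S_{i-1}.$$

A split made by Probe costs at most $w(D^+)/s$, and it moves a copy of every vertex in $D^+$. So these splits cost at most $4\ell^3w(V)/s$ in total, where $w$ denotes the final weights. By Lemma 10 and the choice of $s$, this is at most $S_{i-1}/(8\ell)+\mathrm{negl}$.

A correction is followed by a split with probability at most $1/B$, using fresh coins. That split has cost $\lesssim\gamma^{-2}rk$. By Lemma 11 and the choice of $B$, the expected total cost of these splits is at most $\mathbb ES_{i-1}/(8\ell)+\mathrm{negl}$.

Summing over the covers $j\ge i$ gives
$$\mathbb ES_i\le\tfrac14\mathbb ES_{i-1}+\mathrm{negl}.$$
These expectations are finite. Therefore $\mathbb ES_0\le n^2$, and $\mathbb ES_{\ell-1}$ is negligible. Every split costs at least $\lambda$, so Markov's inequality and a union bound over the nodes prove the first statement.

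Consider the root before its first split. It has $Z=0$, empty targets, and zero residue, and its hypotheses have negligible mass. Any firing of one of its tests would be an error. So its weights stay negligible, and Probe never splits. ∎

## C Analysis: Error

**Lemma 13.** *In the ideal run, Fit$(K)$ returns $\hat L$ with $-\varepsilon'K\preceq\hat L-L_t\preceq\varepsilon'K$.*

*Proof.* Fix a target $X$ and put $\Delta=\mathbf 1_X-h$. The last pass was silent and had no error. So, for every link, amplitude and query,
$$|X\cap J_0|\le256M/a^2,\qquad|\Delta(J)|\le768\gamma/a^2. \tag{9}$$

**Domination.** By (6) and (9), every link satisfies
$$\sum_{e\in X}(\nabla_e\alpha)^2\le n^2a_0^2+\sum_a4a^2\,\big|\{e\in X:|\nabla_e\alpha|>a\}\big|\lesssim M.$$
Consecutive approximants in Lemma 4 form links, and there are at most $\ell$ of them. The triangle inequality then gives $\phi^\top L(\mathbf 1_X)\phi\lesssim M\|\phi\|_K^2$ for all $\phi$.

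Let $\zeta=\max_{\|\phi\|_K\le1}|\phi^\top L(\Delta)\phi|$. Since $|\Delta|\le\mathbf 1_X+h=2\cdot\mathbf 1_X-\Delta$, we obtain
$$\sum_e|\Delta(e)|(\nabla_e\phi)^2\lesssim(M+\zeta)\|\phi\|_K^2. \tag{10}$$

**One link.** Write $y=\nabla_e\alpha$ and $z=\nabla_e\beta$. Then
$$yz=\mathrm{clip}_{a_0}(y)\,z+\sum_a\mathrm{band}_a(y)\,z.$$
By the choice of $a_0$, the first term contributes at most $1/U$ to $|\sum_e\Delta(e)yz|$.

Fix $a$. Replacing $z$ by $\mathrm{clip}_{Ua}(z)$ changes $\mathrm{band}_a(y)z$ by at most $a\cdot z^2/(Ua)=z^2/U$. Passing to the labels changes nothing unless $|y|>a/2$. In that case it changes the product by at most $4\gamma Ua^2\le16y^2/U$. So, by (10),
$$\sum_e|\Delta(e)|\,\big|\mathrm{band}_a(y)z-f(e)\big|\lesssim(M+\zeta)/U.$$

Since $|f|\le Ua^2$, the second bound in (9) gives
$$\Big|\sum_e\Delta(e)f(e)\Big|=\Big|\int_0^{Ua^2}\big(\Delta(\{f>\theta\})-\Delta(\{f<-\theta\})\big)\,d\theta\Big|\le1536\,\gamma U=\frac{1536}U.$$
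Summing over the at most $\ell$ amplitudes gives $|\alpha^\top L(\Delta)\beta|\lesssim(M+\zeta)/U$.

**Chaining.** For the link formed by $\phi^r$ and $\phi^{2r}$,
$$\alpha^\top L(\Delta)\beta=(\phi^{2r})^\top L(\Delta)\phi^{2r}-(\phi^r)^\top L(\Delta)\phi^r.$$
These differences telescope to $\phi^\top L(\Delta)\phi$, up to a negligible error. Hence $\zeta\lesssim(M+\zeta)/U$. By the choice of $U$, this implies $\zeta\le\varepsilon'/(2\ell^2)$.

By Lemma 12 the root has $Z=0$, so (3) holds. Summing over the targets proves the lemma. ∎

**Lemma 14.** *In the ideal run, every call to Fit satisfies (2), and every output satisfies (1).*

*Proof.* The initial star lies between $nI_\perp$ and $n^2I_\perp$, so it satisfies (2).

Suppose $K$ satisfies (2), and let $K^*=L_t+2\varepsilon'K+\lambda I_\perp$. This is a graph Laplacian. By Lemma 13,
$$\hat L+\varepsilon'K+\lambda I_\perp\preceq K^*\preceq\hat L+3\varepsilon'K+\lambda I_\perp.$$
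By [BSS12], there is a Laplacian with $O(n/\varepsilon^2)$ edges between $K^*$ and $(1+\varepsilon'/2)K^*$. Rounding its weights up to the grid gives a solution of (7).

Conversely, by Lemma 13 every solution of (7) satisfies
$$L_t+\lambda I_\perp\preceq K'\preceq(1+\varepsilon')(L_t+\lambda I_\perp)+5\varepsilon'K.$$
So (2) is preserved. After $\ell$ rounds, $L_t\preceq K\preceq(1+\varepsilon/2)L_t+3\lambda I_\perp$.

Apply this bound to the indicator vector of a component of the graph. It shows that every edge of $K$ between different components has weight at most $\lambda n$. Hence the output Laplacian vanishes on $\ker L_t$.

Deleting the light edges subtracts at most $\lambda n^2I_\perp$. The nonzero eigenvalues of $L_t$ are at least $n^{-2}$. Now (1) follows from $\lambda=\varepsilon/(8n^4)$. ∎

## D Wrapping Up the Proof

*Proof of Theorem 3.* We first take the hidden objects from a random oracle.

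**The ideal run completes.** Aborts have negligible probability by Lemmas 8 and 12.

Fix one hidden object. Fix all other randomness, including the adversary's, except for the coins of the tests on this object. The stream, covers and hypotheses are then functions of the answers to these tests. Whether an answer errs is also determined by the answers. So the run defines an analyst.

Apart from the last test, a fired test that involves $e$ doubles or marks an endpoint of $e$. One object serves at most $3\ell$ covers. So each pair is involved in $\lesssim B$ fired tests, and the analyst is $N$-bounded.

The size conditions of Lemmas 6 and 7 hold by truncation, by the definition of the guards, and, in Step 3, by (6) and the silence of Step 2. There are polynomially many passes and at most $2^{6\ell r}$ links of size $r$, so the bounds on the number of tests hold as well. A union bound over the hidden objects shows that errors have negligible probability.

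**The algorithm agrees with the ideal run.** Call a guard *violated* if $\xi(G)>2p|G|+\Lambda$. A violated guard fires, and so errs, with probability at least $1/2$. Hence violations have negligible probability.

Suppose no guard is violated, and consider decoding a pair $e$ at scale $k$. By (6), $p\le\Lambda/k\le\Lambda R_e$. Let $g=A_P\psi$ be the vector used. Its noise test was silent and correct, so $\|g\|^2\lesssim s/R_e$. Therefore
$$\sum_{e'}\xi_{e'}\min(1,g_{e'}^2)=\int_0^1\xi(\{g^2>\theta\})\,d\theta\le2p\|g\|^2+\Lambda\lesssim s\Lambda.$$
The same bound is immediate when $p=1$. By the choice of $W$, the sum is at most $W/300$.

In one CountSketch row, $e$ collides with a masked entry of magnitude above $1$ with probability at most $1/300$. By Chebyshev's inequality, the remaining entries contribute $1/5$ or more with probability at most $25/300$. So the median of $O(\ell)$ rows decodes $\xi_eY_\nu(e)$ exactly, except with probability $2^{-\ell}$.

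The ideal run does not depend on the CountSketch hash functions, and it calls for only polynomially many distinct decodings. So all of them succeed, except with negligible probability.

Now couple the two runs by using the same uniform variable for each test. They give the same answers on untruncated tests. A truncated test must fire in an error-free ideal run. Its real firing probability is at least as large, so it fires in the algorithm too. The runs therefore coincide, and by Lemma 14 all outputs are correct with probability at least $1-\delta$.

**Space complexity.** There are at most $\ell^2$ active covers, each with $O(\ell^2n)$ copies. A copy stores $\mathrm{poly}(\ell/\varepsilon)$ records and sketch entries. Cutoffs are $O(\ell)$-bit dyadic numbers, and each vertex meets only $O(\ell^2)$ cutoffs other than $0$ and $1$. So all stored numbers have $\mathrm{poly}(\ell/\varepsilon)$ bits.

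The computation enumerates objects of $n\cdot\mathrm{poly}(\ell/\varepsilon)$ bits and recomputes hypothesis weights on demand. Matrix inversion and semidefiniteness tests reduce to characteristic polynomials, which need only polylogarithmic working space [Ber84]. Sampling the coins to $n\cdot\mathrm{poly}(\ell/\varepsilon)$ bits of precision changes the whole run negligibly. The algorithm halts if it would exceed the resulting memory bound.

**Removing the oracle.** We use Newman's argument [New91]. Each analyst above is a binary decision tree, and a path in it is determined by its fired tests.

Because repeated tests are skipped, a fired test is identified by $O(\ell)$ bits together with its nonzero labels. Apart from the last test, a firing doubles or marks at least one vertex, including every vertex that has a nonzero label. Each vertex is doubled or marked $\lesssim B$ times and has $O(\ell^2)$ copies per cover.

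So, for some $S=n\cdot\mathrm{poly}(\ell/\varepsilon)$, the tree has at most $2^S$ leaves. Its depth, and the description length of each test, are also at most $2^S$. There are at most $\exp(2^{O(S)})$ analysts that obey these bounds and the hypotheses of Lemma 6 or Lemma 7.

For each type of hidden object, draw a list of $2^{O(S)}$ independent values. By Hoeffding's inequality and a union bound, some list has the following property. For every such analyst, the error probability on a uniform entry of the list exceeds the error probability on a fresh object by at most $2^{-\ell}$.

These lists form the table. Each node stores a private uniform $O(S)$-bit index for each of its hidden objects. The bound on errors above was proved with all other randomness fixed, so it still holds. No other step used the distribution of the hidden objects. ∎
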